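\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\renewcommand{\H}{\mathbb{H}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Ht}{\mathrm{ht}}
\newcommand{\dist}{\mathrm{dist}}
\DeclareMathOperator{\ord}{ord}
\newcommand{\eps}{\varepsilon}

\title[Optimal exponents at every base point]{Optimal Diophantine Exponents for $\mathrm{SL}(3)$ at Every Base Point}
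\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Jana and Kamber conjectured that \emph{every} orbit of $\SL_n(\Z[1/p])$ in $\SL_n(\R)/\SO_n(\R)$ has the optimal Diophantine exponent, and proved this for $n=3$ under the Generalized Ramanujan Conjecture. We prove the case $n=3$ unconditionally. The same argument gives an expansion theorem for arbitrary sets. On every compact quotient of the building of $\PGL_3(\Q_p)$, and on every irreducible compact quotient of its product with a homogeneous space, the Hecke correspondences expand all sets essentially as much as they would if the spectrum were tempered. No bound for cusp forms on $\GL(3)$ is used beyond property $(T)$. We show instead, by incidence geometry in the building, that a set which expands badly gives rise to a smaller one.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main Theorems}
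Fix a prime $p$ and an invariant Riemannian metric on $\H^n=\SL_n(\R)/\SO_n(\R)$. For $\gamma\in\SL_n(\Z[1/p])$ let $\Ht(\gamma)$ be the least $k\ge0$ for which $p^k\gamma$ is integral. The following exponents are due to Ghosh, Gorodnik and Nevo \cite{GGN}, with the normalization of Jana and Kamber \cite{JK}.

\begin{defn}
For $x,x_0\in\H^n$, let $\kappa(x,x_0)$ be the infimum of those $\zeta$ for which
\[
\dist(x,\gamma x_0)\le\eps,\qquad \Ht(\gamma)\le\zeta\,\tfrac{n+2}{2n}\log_p(\eps^{-1})
\]
is solvable in $\gamma\in\SL_n(\Z[1/p])$ for all small $\eps$. For fixed $x_0$ it takes the same value $\kappa(x_0)$ for almost every $x$.
\end{defn}

Comparing volumes gives $\kappa(x_0)\ge1$, and \cite{GGN} gives $\kappa(x_0)\le n-1$ for $n\ge3$. For \emph{almost every} $x_0$ one has $\kappa(x_0)=1$. This is proved in \cite{JK} for $n\le3$ and by Assing and Jana \cite{AJ} for $n\ge4$; see also \cite{FGN}. These proofs average over $x_0$ and apply a density theorem for automorphic forms.

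Jana and Kamber conjectured that $\kappa(x_0)=1$ for \emph{every} $x_0$. Under the Generalized Ramanujan Conjecture (GRC) this holds for $n=2$ \cite{GGN} and for $n=3$ \cite[Theorem 4]{JK}. Unconditionally, Assing and Humphries \cite{AH} proved it at the Heegner points of $\H^2$. We prove the conjecture in the first case of higher rank.

\begin{theorem}\label{thm:main}
For every prime $p$ and every $x_0\in\H^3$ we have $\kappa(x_0)=1$.
\end{theorem}

A density theorem alone does not give this, since the few non-tempered forms might all be large at $x_0$. Our proof is combinatorial, and its main part applies to all lattices and all sets.

Let $G=\PGL_3(\Q_p)$, and let $\B$ be the vertex set of its building, that is, the set of lattices in $\Q_p^3$ up to scaling. Let $M$ be a connected Riemannian manifold, possibly a point, with a closed transitive group $H$ of isometries. Let $\Gamma<H\times G$ be a lattice with dense orbits on $M$, and let $\mu$ be the natural probability measure on
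\[
X=\Gamma\backslash(M\times\B).
\]
An \emph{$\eps$-ball} in $X$ is the image of a set $B(q,\eps)\times\{x\}$. The \emph{Hecke neighbourhood} of $A\subset X$ is
\[
T_kA=\{(q,y)\mid y\subset x\text{ with index }p^k\text{ for some }(q,x)\in A\}.
\]
A lattice has $\asymp p^{2k}$ sublattices of index $p^k$, so $\mu(T_kA)\ll\min\{1,p^{2k}\mu(A)\}$. Temperedness would give the reverse inequality up to a power of $k$. It turns out that temperedness is not needed.

\begin{theorem}\label{thm:exp}
For every $\eta>0$ there is $c=c(p,M,\eta)>0$ with the following property. Suppose that $X$ is compact and $0<\eps\le1$, and let $1/\mathcal N$ be the least measure of an $\eps$-ball. Then for every union $A$ of $\eps$-balls and every $k\ge0$,
\[
\mu(T_kA)\ge c\,\mathcal N^{-\eta}\min\{1,\;p^{2k}\mu(A)\}.
\]
\end{theorem}

The constant does not depend on $\Gamma$. Property $(T)$ by itself gives essentially $p^k$ in place of $p^{2k}$.

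\begin{cor}\label{cor:main}
Let $\eta>0$.
\begin{enumerate}
\item Let $X$ be compact, with $d=\dim M>0$. For every $q_0\in M$, almost every $q\in M$ and all small $\eps$, some $\gamma\in\Gamma$ satisfies $\dist(\gamma q,q_0)\le\eps$ and is represented in $G$ by a matrix over $\Z_p$ with $|\det|_p^{-1}\le\eps^{-d/2-\eta}$.
\item Let $X=\Gamma\backslash\B$ for a torsion-free lattice $\Gamma<G$. For every $x\in X$, the sets $T_k\{x\}$ with $k\le(\frac12+\eta)\log_p|X|$ contain all but $o(|X|)$ vertices as $|X|\to\infty$.
\end{enumerate}
\end{cor}

Both exponents are optimal, by counting. Part (1) covers, for instance, $p$-arithmetic subgroups of $\mathrm{PU}(3)$ that split at $p$, acting on any homogeneous space of $\mathrm{PU}(3)$. For Ramanujan complexes, part (2) follows from the work of Lubetzky, Lubotzky and Parzanchevski \cite{LLP}.

\subsection{Almost-covering}
For $M=\H^3$ and $\Gamma=\PGL_3(\Z[1/p])$, the space $X=\SL_3(\Z)\backslash\H^3$ parametrizes Euclidean lattices up to similarity. It is not compact. We will show that nevertheless
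\begin{equation}\label{eq:cover}
\mu(T_kB(x_0,\eps))\gg_{x_0,\eta}\eps^{\eta}\min\{1,p^{2k}\eps^5\}.
\end{equation}
Thus the $\eps$-balls around $\eps^{-5}$ Hecke translates of $x_0$ cover a set of measure $\eps^{o(1)}$. Theorem \ref{thm:main} follows from this and the spectral gap.

\subsection{Outline of the proof}
We argue by contradiction, along a sequence of counterexamples. Sizes are recorded on a logarithmic scale by the coarse dimension of Hrushovski \cite{Hr} (see also \cite{BB}), which obeys the rules of entropy.

Cyclic superlattices and sublattices of a vertex $x$ behave like the points and lines of a projective plane. If $A$ expands badly, a typical geodesic leaving a vertex $x$ of $A$ collides with many others. We call the amount of collision its \emph{defect}. There are three steps.

First, we prove that in a Weyl chamber the defect can grow in only one of the two fundamental directions (Proposition \ref{prop:rigid}). This is modelled on the structure theorem of Nevo and Zimmer \cite{NZ} and on the high entropy method of Einsiedler and Katok \cite{EK}. We do not use their results. A different quantitative form of \cite{NZ} appears in \cite{GMSY}.

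Second, two colliding geodesics determine a point in the plane at $x$, which we call a \emph{hub}. By the first step a generic line contains only one hub. Estimates for radial projections then force the hubs to lie on a single line $V$, determined by $x$.

Third, $V$ is itself a vertex. A Fourier argument, patterned on relative property $(T)$ for $\SL_2\ltimes\Q_p^2$, shows that the map $x\mapsto V$ has fibres of the largest possible size. Its image is a smaller set with the same defect.

Iterating gives ever smaller sets, which is impossible if $X$ is compact. For $\SL_3(\Z)$ the sets could escape into the cusp. We rule this out by counting plane sections of lattices.

\subsection{Generalizations and Open Problems}
We do not prove the conjecture for $n=2$ or $n\ge4$. The first step has no analogue in rank one, and for $n\ge4$ one would have to replace $V$ by subspaces of every dimension. Also, Theorem \ref{thm:exp} concerns supports. It does not give the $L^2$-bound of the local density conjecture stated at the end of \cite{JK}.

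\subsection{Structure of the article}
Sections \ref{sec:dim} and \ref{sec:inc} contain the preliminaries. The three steps occupy Sections \ref{sec:rigid}, \ref{sec:hubs} and \ref{sec:descent}. We prove Theorem \ref{thm:exp} and Corollary \ref{cor:main} in Section \ref{sec:exp}, and Theorem \ref{thm:main} in Section \ref{sec:cusp}.

\subsection{Notation}
Implied constants may depend on $p$ and $M$. The letter $\delta$ always denotes a dimension.

\section{Preliminaries - Dimension Theory}\label{sec:dim}

\subsection{Coarse dimension}
Fix $M$, together with sequences of lattices $\Gamma_i$, radii $\eps_i\le1$, unions of $\eps_i$-balls $A_i\subset X_i$, and real numbers $N_i\to\infty$. Limits are taken along a fixed non-principal ultrafilter, and statements about sequences are meant for most $i$. We drop the index $i$.

For a $\Gamma$-invariant Borel set $S\subset M\times\B^k$, let $\mu(S)$ be the integral over $(q,x_1)\in X$ of the number of $(x_2,\dots,x_k)$ with $(q,x_1,\dots,x_k)\in S$. This is the quotient measure of $S$, so the order of the vertices does not matter. We write $S^\eps$ for the $\eps$-neighbourhood of $S$ in the variable $q$.

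Choose a countable family of sequences of $\Gamma$-invariant Borel sets $S\subset M\times\B^k\times\Z^l$, called \emph{definable}, as follows. It contains the relation $(q,x)\in T_kA$, the relation giving the relative position of two vertices, addition and order on $\Z$, and the conditions $k\le rN$ for $r\in\Q$. It is closed under Boolean operations, under adding, permuting and identifying variables, under $S\mapsto S^\eps$, and under
\[
S\mapsto\big\{(q,b)\ \big|\ \#\{a\mid(q,a,b)\in S\}\ge p^{rN}\big\}\qquad(r\in\Q).
\]

Fix a sequence $(q,x_*)\in M\times\B$, to be specified in Section \ref{sec:exp}. A \emph{tuple} is a finite list of sequences of vertices at distance $O(N)$ from $x_*$, and of integers of size $O(N)$. Put
\begin{align*}
\delta(a/b)&=\inf_{S\ni(q,a,b)}\lim N^{-1}\log_p\#\{a'\mid(q,a',b)\in S^\eps\},\\
h(a)&=\inf_{S\ni(q,a)}\lim N^{-1}\log_p\mu(S^\eps),
\end{align*}
where $S$ is definable, and $h$ is used only for tuples of vertices. Integers have dimension zero, and we adjoin them silently when we need to prescribe exact distances. Write
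\[
I(a;a'/b)=\delta(a/b)+\delta(a'/b)-\delta(a,a'/b).
\]
If this vanishes, $a$ and $a'$ are \emph{independent} over $b$.

We call $a'$ a \emph{copy} of $a$ if there is $C$ such that $(q,a')\in S^{C\eps}$ for all definable $S\ni(q,a)$. It is a copy \emph{over $b$} if $(a',b)$ is a copy of $(a,b)$.

\begin{lemma}\label{lem:dim}
\begin{enumerate}
\item We have $0\le\delta(a/b,c)\le\delta(a/b)$, and
\[
\delta(a,a'/b)=\delta(a/b)+\delta(a'/a,b),\qquad h(a,b)=h(b)+\delta(a/b).
\]
\item Given $b$, any sequence of sets of tuples of size $p^{(r-o(1))N}$ has an element $a$ with $\delta(a/b)\ge r$.
\item Being a copy is an equivalence relation which preserves $\delta$, $h$ and relative positions. A copy of $b$ extends to a copy of $(a,b)$.
\item Given $a,b,c$, there is a copy of $a$ over $b$ which is independent of $c$ over $b$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $S$ witnesses $\delta(a/b)<r\in\Q$. Keep only those $(q_1,a_1,b_1)\in S$ for which the fibre of $S^\eps$ over $(q_1,b_1)$ has fewer than $p^{rN}$ elements. A ball of radius $C\eps$ is covered by $O_C(1)$ sets of diameter less than $\eps$. So \emph{all} fibres of $S^{C\eps}$ now have $O_C(p^{rN})$ elements. Similarly $\mu(S^{C\eps})\ll_C\mu(S^\eps)$. Thus $\eps$ may be replaced by $C\eps$ in the definitions.

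Intersecting such sets gives ``$\le$'' in the identities of (1). Conversely, let $S\ni(q,a,a',b)$ and $r<\delta(a'/a,b)$ with $r\in\Q$. The set over which $S^\eps$ has at least $p^{rN}$ values of the variable $a'$ is definable and contains $(q,a,b)$. This gives ``$\ge$''.

For (2), enumerate the definable $S$ for which the fibre of $S^\eps$ over $(q,b)$ has exponent less than $r$. Choose $a_i$ outside the first $n(i)$ of these fibres, with $n(i)\to\infty$ slowly. Choosing $a_i$ at the same time inside the thickenings of more and more definable sets containing $(q,a,b)$ proves (4).

If $b'$ is a copy of $b$, the same diagonal argument gives $q'$ within $O(\eps)$ of $q$ such that $(q',b')$ and $(q,b)$ lie in the same definable sets. Definable sets are closed under projection, so we can also find $a'$ for which this holds for $(q',a',b')$ and $(q,a,b)$. With the first paragraph this proves (3).
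\end{proof}

\subsection{The limit building}
Choose coordinates with $x_*=\Z_p^3$. Let $\F$ be the ring of sequences $\alpha$ in $\Q_p$ with $|\alpha|_p\le p^{O(N)}$, modulo those with $\ord_p(\alpha)/N\to\infty$. It is a field with the real valuation $\lim\ord_p(\alpha)/N$. Let $\OO$ be its valuation ring, and let $\varpi^t$ be the class of $p^{\lfloor tN\rfloor}$.

A sequence of vertices defines a free $\OO$-lattice in $\F^3$ up to scaling. Let $|x-y|$ be the difference between the largest and smallest valuations of the elementary divisors of $y$ relative to $x$. A ball of radius $k$ in $\B$ has $\ll k^2p^{2k}$ vertices, so
\begin{equation}\label{eq:lip}
\delta(y/x)\le2|x-y|.
\end{equation}
Hence $\delta$ and $h$ are $2$-Lipschitz in each vertex, and depend only on the $\OO$-lattices. From now on a \emph{vertex} is such a lattice. A vertex obtained from a tuple $b$ by sums, intersections and scalings has dimension zero over $b$, and we say that it is \emph{determined} by $b$.

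A basis $f_1,f_2,f_3$ of $x$ is a \emph{frame}. It defines the vertices
\[
v(a,b)=\varpi^{-a}\OO f_1+\varpi^{-b}\OO f_2+\OO f_3,\qquad v(0,0)=x.
\]

\subsection{Points and lines}
A \emph{point} of depth $t$ at $x$ is a lattice $P\supset x$ with $P/x\cong\OO/\varpi^t$. A \emph{line} of depth $t$ at $x$ is a lattice $L\subset x$ with $x/L\cong\OO/\varpi^t$. They are the points and lines of the projective plane over $\OO/\varpi^t$. Note that $y$ is a line at $x$ if and only if $x$ is a point at $y$.

For $s\le t$ the \emph{truncations} are $P_s=P\cap\varpi^{-s}x$ and $L_s=L+\varpi^sx$. We say that $P$ \emph{lies on} $L$ if they are incident at the smaller of their depths. Two points are \emph{transversal} if their truncations differ at every positive depth. They then lie on a unique line of the smaller depth. Dually, two transversal lines meet in a unique point. For example, $v(0,t)$ lies on $v(-t,0)$, and the line through $v(t,0)$ and $v(0,t)$ is $v(t,t)$.

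If $P$ has depth $t$ and lies on a line $L$ of depth at least $t$, counting gives
\begin{equation}\label{eq:online}
\delta(P/x,L,P_s)\le t-s,
\end{equation}
and dually. Let $B$ be a tuple containing $x$. A point or line $P$ of depth $t$ is called, over $B$,
\begin{itemize}
\item \emph{generic} if $\delta(P/B)=2t$;
\item \emph{widely spread} if $\delta(P_s/B)>s$ for $0<s\le t$;
\item \emph{spread} if $\delta(P_s/B)\ge s$ for $0<s\le t$;
\item \emph{diffuse} if $\delta(P_s/B)>0$ for $0<s\le t$.
\end{itemize}
A point is \emph{flat} if it lies on a line $\ell$ of positive depth with $\delta(\ell/B)=0$. A line $L$ of depth $w\ge t$ containing $P$ is \emph{generic through $P$} if $\delta(L/B,P)=2w-t$, the largest possible value. When $B$ is not mentioned, $B=x$.

We use two facts repeatedly. A point on a generic line of at least the same depth is spread, by the dual of \eqref{eq:online}. A diffuse point is transversal to any point independent of it.

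\subsection{The spectral gap}
By Oh \cite{Oh}, in a unitary representation of $G$ without $\SL_3(\Q_p)$-fixed vectors, the coefficients of spherical unit vectors at $\mathrm{diag}(p^k,1,1)$ are $\ll(k+1)p^{-k/2}$. The image of $\SL_3(\Q_p)$ has index at most $9$ in $G$, and $G$ acts ergodically on $\Gamma\backslash(M\times G)$. So for $S,S'\subset X$, the triples $(q,x,y)$ with $(q,x)\in S$, $(q,y)\in S'$ and $x/y\cong\Z/p^k$ have measure
\[
\ll p^{2k}\mu(S)\mu(S')+(k+1)p^{3k/2}\sqrt{\mu(S)\mu(S')}.
\]
It follows that if $y$ is a line of depth $t$ at $x$, and $h<0$ on all its truncations, then
\begin{equation}\label{eq:T}
\delta(y/x)+\delta(x/y)\le3t.
\end{equation}
Indeed, the second term dominates when $h(x)+h(y)\le-t$, and the general case follows by subdividing the segment.

\section{Preliminaries - Incidence Geometry}\label{sec:inc}

In this section all points and lines are at one vertex $x$. All dimensions are over a fixed tuple containing $x$, which we omit. Each statement has a dual.

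\begin{lemma}\label{lem:two}
Let $P$ lie on $L$, both of depth $t$. If $L$ is diffuse over $P$, then $I(P;L)\ge\delta(P)/2$.
\end{lemma}

\begin{proof}
An independent copy $L'$ of $L$ over $P$ is transversal to $L$, so $L,L'$ determine $P$. Hence $\delta(P)+2\delta(L/P)=\delta(L,L')\le2\delta(L)$.
\end{proof}

\begin{lemma}\label{lem:half}
Let $P,Q$ be independent transversal points, joined by the line $\ell$.
\begin{enumerate}
\item If $\ell$ is diffuse over $Q$, then $\delta(\ell_{s}/P,Q_r)\ge\frac12\delta(Q_{s}/Q_r)$ for $r\le s$.
\item If $P$ is diffuse and not flat, and $Q$ is a copy of $P$, then $\ell$ is diffuse over $P$ and over $Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $P'$ be an independent copy of $P$ over $Q$, joined to $Q$ by $\ell'$. Then $\ell,\ell'$ are transversal, so $\ell_s,\ell'_s$ determine $Q_s$. As $Q$ is independent of $(P,P')$, we get $\delta(Q_s/Q_r)=\delta(Q_s/P,P',Q_r)\le2\delta(\ell_s/P,Q_r)$.

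(2) Suppose $\delta(\ell_r/P)=0$ with $r>0$. Then $I(\ell_r;Q)=0$, so $Q$ is diffuse over $\ell_r$. The dual of Lemma \ref{lem:two} gives $\delta(\ell_r)=0$, and $P$ is flat. The same argument applies with $P$ and $Q$ exchanged.
\end{proof}

Next we need the analogue over $\Z/p^k$ of the spectral incidence bound of Vinh \cite{Vi}; compare the high-low method of \cite{GSW}. Let $J_j$ send a function on $\mathbb P^2(\Z/p^j)$ to its averages over lines. We use probability measures on points and on lines. Both $J_j$ and its adjoint restrict to the corresponding operators modulo $p^{j-1}$. Two points that agree modulo $p^i$ but not modulo $p^{i+1}$, with $i<j$, lie on $p^i$ common lines. A single point lies on $p^{j-1}(p+1)$ lines. Therefore
\begin{equation}\label{eq:J}
\|J_jf\|_2=\frac{p^{j/2}}{p^{j-1}(p+1)}\|f\|_2\le p^{-j/2}\|f\|_2
\end{equation}
whenever $f$ is orthogonal to the functions modulo $p^{j-1}$.

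\begin{lemma}\label{lem:inc}
If $P$ lies on $L$, both of depth $t$, then
\[
t-I(P;L)\le\tfrac12\max_{0\le s\le t}\big(3s-\delta(P_s)-\delta(L_s)\big).
\]
\end{lemma}

\begin{proof}
Let $k=\lfloor tN\rfloor$ and $\gamma>0$. Choose a definable set containing $P$ whose thickened fibre $E$ has size at most $p^{(\delta(P)+\gamma)N}$. We may assume that $E$ has at most $p^{(\delta(P/P_s)+\gamma)N}$ elements above each point of depth $s$, for all $s$ in a $\gamma$-net of $[0,t]$. Let $\alpha_j$ be the density of the uniform probability measure on $E$, reduced modulo $p^j$. Then $\|\alpha_j\|_2^2\le p^{(2s-\delta(P_s)+O(\gamma))N}$ for $j=sN$. Define $E'$ and $\beta_j$ in the same way for $L$. By \eqref{eq:J}, the number of incident pairs in $E\times E'$ is
\[
\ll|E||E'|p^{-k}\sum_{j\le k}p^{-j/2}\|\alpha_j\|_2\|\beta_j\|_2.
\]
This bounds $\delta(P,L)$. Let $\gamma\to0$.
\end{proof}

The first two parts of the next lemma are forms of the projection theorems of Kaufman \cite{Ka} and Orponen \cite{Or}.

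\begin{lemma}\label{lem:proj}
Let $P$ have depth $t$.
\begin{enumerate}
\item If $L$ has depth $w$ and is generic through $P$, then $\delta(L)\ge2w-\max_{s\le t}(s-\delta(P_s))$. In particular, $L$ is generic if $P$ is spread.
\item Let $P$ be spread, and let $Q$ be an independent widely spread point of depth $t$. Then the line joining them is generic through $P$.
\item Let $P$ lie on a widely spread line $L$ of depth $t$, with $\delta(P_s/L)\ge s/2$ for all $s$. Then $P$ is widely spread.
\end{enumerate}
\end{lemma}

\begin{proof}
For a point or line $R$, the function $s\mapsto2s-\delta(R_s)$ is non-decreasing. We use this each time we apply Lemma \ref{lem:inc}.

(1) Since $\delta(L/L_t)=2(w-t)$, we may take $w=t$. Put $a=2t-\delta(L)=t-I(P;L)$. Then $a\le\frac12a+\frac12\max_s(s-\delta(P_s))$.

(2) Let $\ell$ be the line and $a=2t-\delta(\ell)$. Independence gives $I(P;\ell)+I(Q;\ell)\le\delta(\ell)$, that is,
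\[
a\le\big(t-I(P;\ell)\big)+\big(t-I(Q;\ell)\big).
\]
The first bracket is at most $a/2$. The second is either at most $0$ or less than $a/2$. So $a=0$ and both brackets vanish, which gives $\delta(\ell/P)=t$.

(3) For $s>0$ put $a=2s-\delta(P_s)$. Then $a-s/2\le s-I(P_s;L_s)$, and the right side is either at most $0$ or less than $a/2$. Hence $a<s$.
\end{proof}

\begin{lemma}\label{lem:mix}
Let $P$ be a generic point of depth $t$, and $L$ a generic line of depth at least $t$. Suppose that, for some $0<\eta\le t$, the point $P$ lies on $L_\eta$ and $\delta(P/L_\eta)=2t-\eta$. Then some copy $P'$ of $P$ lies on $L$ and has $\delta(P'/L)=t$.
\end{lemma}

\begin{proof}
Let $j=\lfloor\eta N\rfloor$, $k=\lfloor tN\rfloor$ and $0<\gamma<\eta/2$. Let $S$ be a definable set containing $P$. For a line $\ell$, let $\sigma_j(S,\ell)$ be the proportion of elements of $S$ among the points modulo $p^k$ that are incident to $\ell$ modulo $p^j$. By hypothesis $\sigma_j(S^\eps,L)\ge p^{-o(N)}$. By \eqref{eq:J}, $\sigma_k(S^{2\eps},\cdot)-\sigma_j(S^{2\eps},\cdot)$ has $L^2$-norm at most $p^{-j/2}$.

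Consider the lines with $\sigma_j(S^\eps,\ell)\ge p^{-\gamma N}$ and $\sigma_k(S^{3\eps},\ell)\le p^{-2\gamma N}$. After a slight change of the thresholds this condition is definable. Its thickened fibre contains a proportion $\ll p^{2\gamma N-j}$ of all lines, so $L$ does not satisfy it. Thus, for all $S$ and $\gamma$, the set $S^{3\eps}$ has $\gg p^{(t-2\gamma)N}$ points on $L$. The diagonal argument of Lemma \ref{lem:dim} produces $P'$.
\end{proof}

\section{Rigidity of the Defect}\label{sec:rigid}

The \emph{defect} of a line $L$ of depth $w$ at $x$ is $2w+h(x)-h(L)$. If $L$ is generic, this equals $\delta(x/L)$. The aim of this section is the following.

\begin{prop}\label{prop:rigid}
Fix a frame at $x$ and write $x(s,k)=v(-s,k)$. Let $a,b\ge0$ satisfy $\delta(x(a,b)/x)=2a+2b$ and $h(x)+2a+2b<0$. Then, on $[0,a]\times[0,b]$, the function
\[
D(s,k)=\delta(x/x(s,k))=2s+2k+h(x)-h(x(s,k))
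\]
depends only on $s$ or only on $k$.
\end{prop}

\subsection{Colliding geodesics are collinear}

\begin{lemma}\label{lem:flat}
Let $y$ be a generic line at $x$, with $h(y)<0$. Regard $x$ as a point at $y$, and put $\varphi(r)=\delta(x_r/y)$. Suppose that $\int_0^U|\varphi'-c|=o(U)$ as $U\to0$, for some $c>0$. Then $x$ is flat over $y$.
\end{lemma}

\begin{proof}
Suppose not. Let $x'$ be an independent copy of $x$ over $y$. Take a frame at $y$ with $x_a=v(a,0)$ and $x'_b=v(0,b)$. The vertices $y$, $x$ and $v(a,b')$ determine the joining line $v(b',b')$. So Lemma \ref{lem:half} gives
\begin{equation}\label{eq:fresh}
\delta(v(a,b')/y,x,x'_b)\ge\tfrac12\big(\varphi(b')-\varphi(b)\big)\qquad(b<b').
\end{equation}
The tuple $(y,x,x'_b)$ determines every $v(a'',b'')$ in our square with $b''\le b$. The same statements hold with the coordinates exchanged.

\emph{An upper bound.} Let $z=v(a,a)$. We have
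\[
2a+\varphi(a)=\delta(x'_a/x_a)\le\delta(z/x_a)+\delta(x'_a/z).
\]
Also $\delta(x'_a/z)\le2a+h(x'_a)-h(z)=\varphi(a)+h(y)-h(z)$. Therefore
\begin{equation}\label{eq:count}
h(v(a,a))-h(y)\le\delta(v(a,a)/v(a,0))-2a\le0.
\end{equation}
We will show that $h$ in fact increases along the diagonal.

\emph{Local dimensions.} Identify $v(a,b)$ with $(a,b)\in[0,U]^2$, where $U$ is small. Let $e_0,\dots,e_5$ be
\[
(1,0),\ (1,1),\ (0,1),\ (-1,0),\ (-1,-1),\ (0,-1).
\]
The vertices $E_j=v+ue_j$ are alternately points and lines of depth $u$ at $v$, and consecutive ones are incident.

Along a line in direction $e_j$, the quantity $\delta(E_j/v)$ is a subadditive function of the interval $[v,E_j]$, bounded by $2u$. Taking the supremum over partitions gives an additive function of intervals, with some density $d_j\in[0,2]$. As $u\to0$,
\[
\delta(E_j/v)/u\to d_j(v)\quad\text{in }L^1.
\]
Indeed, the left side is at most the average of $d_j$ over $[v,E_j]$, while its integral is at least the sum over any fixed partition, minus $O(u)$. The derivative of the Lipschitz function $h$ in direction $e_j$ is $d_j-d_{j+3}$. Since $e_1=e_0+e_2$, almost everywhere
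\begin{equation}\label{eq:grad}
\partial_{e_1}h=(d_0-d_5)+(d_2-d_3).
\end{equation}

We claim that $I(E_j;E_{j+2}/v)/u\to0$ in $L^1$. The vertices $v+nue_j$ and $E_{j+2}$ determine $v+nue_j+ue_{j+2}$. So for $m\ge1$,
\[
\delta(v+mue_j/v)-2u\le\sum_{n<m}\delta\big(v+(n+1)ue_j\,/\,v+nue_j,\ v+nue_j+ue_{j+2}\big).
\]
Integrate over $v$, divide by $mu$, and let $u\to0$ and then $m\to\infty$. This proves the claim.

Let $I_{j,j+1}$ be weak limits of $I(E_j;E_{j+1}/v)/u$ along a common sequence $u\to0$. The general inequality $I(a;b)+I(b;c)\le\delta(b)+I(a;c)$ and the claim give
\begin{equation}\label{eq:sum}
I_{12}+I_{23}\le d_2,\qquad I_{50}+I_{01}\le d_0.
\end{equation}

\emph{The good set.} Put $\beta=\min\{c,1\}/4$. Call $(a,b)$ good if $\varphi'(a)$ and $\varphi'(b)$ exist and are at least $2\beta$. The other points have measure $o(U^2)$. At a good point, \eqref{eq:fresh} shows that $E_2$ is diffuse over $E_3$ and that $E_1$ is diffuse over $E_0$. Its mirror image shows that $E_1$ is diffuse over $E_2$ and that $E_0$ is diffuse over $E_5$. By Lemma \ref{lem:two},
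\begin{equation}\label{eq:four}
2I_{23}\ge d_3,\quad 2I_{01}\ge d_0,\quad 2I_{12}\ge d_2,\quad 2I_{50}\ge d_5.
\end{equation}
With \eqref{eq:sum} this gives $d_3\le d_2$ and $d_5\le d_0$. So $\partial_{e_1}h\ge0$ on the good set.

Integrate over the strip $0\le a-b\le\theta U$. Since $h$ is Lipschitz and $\theta>0$ is arbitrary, $h(v(a,a))-h(y)\ge-o(U)$ uniformly for $a\le U$. By \eqref{eq:count}, $\int_0^ad_2(a,b)\,db\ge2a-o(U)$. Hence all points of the triangle $b\le a$, outside a set of measure $o(U^2)$, are good and have $d_2\ge2-\beta$.

At such a point $d_5\le1+\beta$ by \eqref{eq:T}. Also $d_1\ge I_{12}+\beta\ge1+\beta/2$, by the mirror image of \eqref{eq:fresh} and by \eqref{eq:four}. Lemma \ref{lem:inc} gives $I_{01}\ge\min\{1,(d_0+d_1-1)/2\}$. Since $d_5\le2I_{50}\le2d_0-2I_{01}$, we obtain
\[
d_0-d_5\ge\min\{1-d_5/2,\ d_1-1\}\ge\beta/2.
\]
Thus $\partial_{e_1}h\ge\beta/2$ there, by \eqref{eq:grad}. Integrating over the strip again gives $h(v(U,U))-h(y)\ge\beta U/2-o(U)$, which contradicts \eqref{eq:count}.
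\end{proof}

\subsection{Proof of Proposition \ref{prop:rigid}}
For $s\le s'$ and $k\le k'$, additivity and \eqref{eq:lip} give
\begin{align*}
\delta(x(s',k')/x,x(s,k))&=2(s'-s)+2(k'-k),\\
\delta(x(s,k)/x(s',k'))&=D(s',k')-D(s,k).
\end{align*}
In particular $D$ is non-decreasing in each variable. We first show that
\begin{equation}\label{eq:corner}
\delta\big(x(s,k)\,/\,x(s',k'),\,x(s,k'),\,x(s',k)\big)=0.
\end{equation}
By moving from $s'$ to $s$ in small steps we may assume $t=s'-s\le k'-k$. At $z=x(s',k)$ consider the points $R=x(s,k)$ and $x(s',k+t)$. The second is generic over $(z,R)$. So their joining line $\ell=x(s,k+t)$ is generic through $R$. By \eqref{eq:T}, $\delta(R/z,R_r)\le t-r$ for all $r$. Lemma \ref{lem:proj}(1) then gives $\delta(\ell/z)\ge t+\delta(R/z)=\delta(R,\ell/z)$. Hence $\delta(R/z,\ell)=0$. As $z$ and $x(s,k')$ determine $\ell$, this proves \eqref{eq:corner}. It follows that
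\begin{equation}\label{eq:super}
0\le D(s,k')-D(s,k)\le D(s',k')-D(s',k).
\end{equation}

If $D(\cdot,b)$ is constant, \eqref{eq:super} shows that $D$ depends only on $k$. Otherwise let $s>0$ be any Lebesgue point of $\partial_sD(\cdot,b)$ at which this derivative is positive. Let $k$ be minimal with $D(s,k)=D(s,b)$. We claim that $k=0$.

Suppose $k>0$. At $y=x(s,k)$ consider the point $R=x(0,k)$ and the line $S=x(s,0)$. By the minimality of $k$, $S$ is diffuse over $y$. By \eqref{eq:super}, $D(\cdot,k)=D(\cdot,b)$ on $[0,s]$. So by Lemma \ref{lem:flat}, $R$ lies on a line $V$ of some depth $0<t\le\min\{s,k\}$ with $\delta(V/y)=0$. The lines $V$ and $S$ are transversal.

Take a frame at $y$ with $R_i=v(i,0)$, $S_j=v(0,-j)$ and $V=v(t,t)$, in which $x(s-i,k-j)=v(i,-j)$. For $i+j\le t$, the lines $v(i+j,j)$ and $v(i,-j)$ at $R_i$ meet in the point $R_{i+j}$. The first line is determined by $R_i$ and $V$. The second has dimension zero over $(y,R_i,S_j)$, by \eqref{eq:corner}. By induction, $\delta(R_{nj}/y,S_j)=0$ whenever $nj\le t$. So $\delta(R_t/y)\le4j$ for every small $j>0$. This contradicts the choice of $s$, and proves the claim.

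Thus $D(s,0)=D(s,b)$. By \eqref{eq:super}, $D$ does not depend on $k$ up to the supremum $s_*$ of such $s$. Beyond $s_*$ the function $D(\cdot,b)$ is constant, so there $D(s_*,0)\le D(s,k)\le D(s,b)=D(s_*,0)$. \qed

\section{Hubs}\label{sec:hubs}

\subsection{Transport along a line}
Let $P$ be a point of depth $j$ on a line $L$ of depth $w\ge2j$ at $x$. Take a frame with $L=v(-w,0)$ and $P=v(0,j)$. For $k\le j$ and $s+k\le w$ put
\[
P^s_k=v(-s,k)=P_k\cap\varpi^{-k}L_{s+k},\qquad P^s=P^s_j,\qquad L^P=P^{w-j}.
\]
Then $P^s$ is a point at $L_s$, and $L^P$ is a line of depth $w-j$ at $P$. At the vertex $L_{w-j}$, the line $L$ passes through the point $L^P$. Hence
\begin{equation}\label{eq:last}
\delta(L/x,L^P)\le j.
\end{equation}

For $k<j$, the lines $P_k$ and $L^P$ at $P$ meet in the point $P_k^{j-k}$. We say that $P$ \emph{splits above $k$} if $\delta(P_k^{j-k}/P,L^P)>0$. In that case
\begin{equation}\label{eq:split}
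\delta(P^s_k/P^s)>0\qquad(j\le s\le w-j),
\end{equation}
because $P$ and $P^s_k$ determine $P_k^{j-k}$, while $P$ and $L^P$ determine $P^s$.

Suppose that $L$ is generic through $P$. Then $L^P$ is generic over $(x,P)$, by \eqref{eq:last}. So by the dual of Lemma \ref{lem:half}(1),
\begin{equation}\label{eq:crit}
\delta(P_k/P)>0\quad\Longrightarrow\quad P\text{ splits above }k.
\end{equation}

\begin{lemma}\label{lem:key}
Let $L$ be a line of depth $w$ at $x$, with $h(x)+2w<0$. Let $P,Q$ be points on $L$ of depth at most $j$, with $\delta(L/x,P,Q,L_j)=2(w-j)$. Let $k$ be maximal with $P_k=Q_k$. If $P$ and $Q$ both split above $k$, then the defect of $L$ is at most $25j$.
\end{lemma}

\begin{proof}
Suppose the defect is larger. Put $z_s=P^s_k=Q^s_k$ and $\Lambda=z_{w-k}$. At $L_j$, the point $z_j$ lies on a line determined by $P$ and $L_j$, so $\delta(z_j/x,P,L_j)\le k$. Together with \eqref{eq:last} for $P_k$, this shows that for $s\ge j$ the line $\Lambda$ at $z_s$ is generic over $(x,P,Q,z_s)$. On this line lie the transversal points $P^s$ and $Q^s$.

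Put $d(s)=\delta(z_j/z_s)=\delta(z_j/z_s,\Lambda)$. By \eqref{eq:lip}, $d(w-2j)>5j$. Choose $s_1<w-2j$ with $d(s_1)=5j$, and let $E=(z_{s_1},\Lambda,P^{s_1},Q^{s_1})$. By \eqref{eq:online}, $\delta(z_j/E)\ge3j$. Let $s\ge j$ be minimal with $\delta(z_s/E)=0$. Then $2j<s\le s_1$, and the point $R=z_{s-j}$ at $z_s$ is diffuse over $(E,z_s)$. This tuple determines $P^s$ and $Q^s$.

We work at $z_s$. Let $R'$ be an independent copy of $R$ over $(E,z_s)$. It is transversal to $R$. No truncation of $R$ of positive depth lies on $\Lambda$. So the line $RR'$ cannot contain truncations of positive depth of both $P^s$ and $Q^s$. Say it contains none of $P^s$. Then the lines $\ell=RP^s$ and $\ell'=R'P^s$ are transversal.

Let $i$ be the depth of $P^s$ at $z_s$. Since $\ell=P\cap\varpi^{-i}z_s$, the line $\Lambda$ is generic over $(z_s,\ell)$. Hence $\delta((P^s)_r/z_s,\ell)=r$ for the truncations of $P^s$ at $z_s$, and $\Lambda$ is generic through $P^s$. As $\ell_r$ and $\ell'_r$ determine $(P^s)_r$, the line $\ell'$ is spread over $z_s$. So is its copy $\ell$. By the dual of Lemma \ref{lem:proj}(1), $P^s$ is generic over $z_s$.

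By \eqref{eq:last} at $z_s$, we now have $\delta(L^P/z_s)=2|L^P-z_s|$. Proposition \ref{prop:rigid} therefore applies to the rectangle from $z_s$ to $L^P$. Its function $D$ is non-constant on one side by \eqref{eq:split}. It is non-constant on the other side because $d(w-2j)>d(s)$. This is a contradiction.
\end{proof}

\begin{lemma}\label{lem:unique}
Let $L$ be a line of depth $w$ at $x$, with $h(x)+2w<0$ and defect greater than $25j$. Suppose that $L$ is generic through a point $P$ of depth $j$. If $\delta(P_k/P)>0$, then $\delta(P_k/x,L_j)=0$.
\end{lemma}

\begin{proof}
Let $Q$ be a copy of $P$ over $(x,L_j)$, independent of $(P,L)$. By \eqref{eq:crit}, both points split above every $k'\le k$. Lemma \ref{lem:key} forces $Q_k=P_k$, and the claim follows by independence.
\end{proof}

\subsection{Defective pairs}

\begin{defn}\label{def:def}
A generic line $L$ of depth $w$ at $x$ forms a \emph{defective pair} $(x,L)$ if there are $\beta,D_0>0$ such that
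\begin{enumerate}
\item[(a)] $h(x)+2w<0$;
\item[(b)] $D(r):=\delta(x/L_r)\ge\beta r$ for all small $r>0$;
\item[(c)] every generic line of depth $w$ at $x$ that is not transversal to $L$ has defect at least $D_0$.
\end{enumerate}
A \emph{hub} is a point $P$ on $L$, of depth $0<j\le D_0/100$, with $\delta(P_k/P)>0$ for all $k<j$.
\end{defn}

Fix a defective pair.

\begin{lemma}\label{lem:hubdim}
A hub $P$ of depth $j$ has $\delta(P/x)=j$. In particular, $L$ is generic through $P$.
\end{lemma}

\begin{proof}
$P$ is spread, since it lies on $L$. For the upper bound fix $k<j$. Take $\eta>0$ small, so that $\delta(P^\eta_k/P^\eta)>0$. At $y=L_\eta$ the point $P^\eta$ lies on $L$, so it is spread over $(x,y)$. By Lemma \ref{lem:dim}(2) there is a line $\tilde L$ of depth $w-\eta$ at $y$ that is generic through $P^\eta$ over $(x,y)$. By Lemma \ref{lem:proj}(1) it is generic over $(x,y)$. Hence it is a generic line of depth $w$ at $x$, with $\tilde L_\eta=L_\eta$.

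By (c), the defect of $\tilde L$ at $y$ is at least $D_0-4\eta$. Lemma \ref{lem:unique} gives $\delta(P^\eta_k/y,\tilde L)=0$. Thus $\delta(P^\eta_k/y)\le I(P^\eta;\tilde L/y)=j$. Let $\eta\to0$ and then $k\to j$.
\end{proof}

\begin{lemma}\label{lem:hub}
There is a hub $P$, of some depth $j$, such that $g(k):=\delta(x/P_k)-k$ is positive at $k=j$ and at arbitrarily small $k$.
\end{lemma}

\begin{proof}
By (b) there are arbitrarily small $t>0$ with $D(r)<D(t)$ for all $r<t$. Fix one, and let $y=L_t$. Then $x$ is diffuse over $y$. Let $x'$ be an independent copy of $x$ over $y$. The lattice $P=x+x'$ is a point of depth $t$ on $L$, and
\[
2t+D(t)=\delta(x'/x)\le\delta(P/x)+\delta(x'/P).
\]
The same holds with $x$ and $x'$ exchanged. Adding the two inequalities, we see that $\delta(P/x)+\delta(x/P)>2t$ holds either for $x$ or for $x'$. By Lemma \ref{lem:dim}(3) we may assume that it holds for $x$.

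Let $j$ be minimal with $\delta(P_j/P)=0$, and replace $P$ by $P_j$. This does not decrease $\delta(x/P)$, and it decreases $\delta(P/x)$ by at most $2(t-j)$. So now $\delta(P/x)+\delta(x/P)>2j$. Hence $j>0$ and $P$ is a hub. By Lemma \ref{lem:hubdim}, $g(j)>0$.

Repeat the construction with any admissible $t'<j$, obtaining a hub $P'$ of depth $j'\le t'$. Replace it by a copy over $(x,L_{t'})$ independent of $(P,L)$. By Lemma \ref{lem:hubdim}, \eqref{eq:crit} and Lemma \ref{lem:key}, we have $P'=P_{j'}$. So $g(j')>0$.
\end{proof}

\begin{prop}\label{prop:flat}
The hub $P$ of Lemma \ref{lem:hub} is flat over $x$.
\end{prop}

\begin{proof}
Suppose not. We will construct a line through two hubs that contradicts Lemma \ref{lem:key}.

Let $Q$ be an independent copy of $P$ over $x$, joined to $P$ by $\ell$. Choose $0<s<g(j)/30$ with $g(k)<g(s)$ for all $k<s$, and put $z=P_s$. For $0<r\le s$,
\[
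\delta(P_{s-r}/z)\ge\delta(x/z)-\delta(x/P_{s-r})>r.
\]
So $x$ is a widely spread line at $z$. In particular $z$ is a hub, and $\delta(z/x)=s$.

The vertex $R=\ell_s=P_s+Q_s$ is a point of depth $s$ at $z$, lying on the line $x$. By Lemma \ref{lem:half}, $\delta(R_r/z,x)\ge\delta(\ell_r/x,P)\ge r/2$. By Lemma \ref{lem:proj}(3), $R$ is widely spread over $z$. The same holds at $Q_s$. In particular,
\begin{equation}\label{eq:wide}
\delta(R/P_s)>s,\qquad\delta(R/Q_s)>s.
\end{equation}

Let $P^+$ be a copy of $P$ over $z$, independent of $(x,P,Q)$. It is a point of depth $n=j-s$ at $z$. It is spread, because $P$ is spread over $x$ and $\delta(z/x)=s$. Let $W$ be the line of depth $s$ at $z$ joining $P^+$ to $R$. By Lemma \ref{lem:proj}(2), $\delta(W/z,P^+)=s$. Extend $W$ to a line $\Lambda$ of depth $n$ through $P^+$ with $\delta(\Lambda/x,P,Q,P^+)=n-s$. Then $\Lambda$ is generic through $P^+$ over $z$, so $\delta(\Lambda/z)=2n$ by Lemma \ref{lem:proj}(1). Moreover,
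\[
\delta(R/z,P^+,\Lambda)=\delta(R/z,P^+,W)=\delta(R/z)-s,
\]
so $I(R;\Lambda/z)\le s$. By construction $(P^+,\Lambda)$ is independent of $(x,Q_s)$ over $(z,R)$. Therefore $\delta(\Lambda/x,P_s,Q_s)\ge2n-s$.

It follows that $x$ and $\Lambda$ are transversal lines at $z$, meeting in $R$. Hence $L'=x\cap\Lambda$ is a line of depth $n$ at $x$ with $L'_s=\ell_s$. It contains $P_s$ and $Q_s$. Given $x$, $z$ and $L'$, the line $\Lambda$ is known up to depth $n-s$, and its last segment passes through the point $L'$. So $\delta(\Lambda/x,z,L')\le s$, and
\[
\delta(L'/x,P_s,Q_s)=2(n-s).
\]

By \eqref{eq:last}, the transported line $L'^{P_s}$, of depth $n-s$, has dimension at least $2(n-s)-s$ over $(P_s,R)$. So $I(R;L'^{P_s}/P_s)\le s$. By \eqref{eq:wide}, $P_s$ splits above $0$ along $L'$. The same holds for $Q_s$.

Finally, $|\Lambda-P^+|=n$ and $h(P^+)=h(P)=h(x)-g(j)$. So $h(L')\le h(x)-g(j)+2n+2s$. The defect of $L'$ is therefore at least $g(j)-2s>25s$, contradicting Lemma \ref{lem:key}.
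\end{proof}

\section{Reduction to a Smaller Set}\label{sec:descent}

\subsection{One step}

\begin{prop}\label{prop:step}
If $(x,L)$ is defective, there is a line $V$ at $x$, of some depth $b>0$, with $\delta(V/x)=0$ and $\delta(x/V)=2b$.
\end{prop}

\begin{proof}
By Proposition \ref{prop:flat}, the hub $P$ lies on a line $V$ of some depth $0<B<j$ with $\delta(V/x)=0$. Fix $0<b<B/3$ with $2b/(B-3b)<\beta$. We show that $\delta(x/V_b)=2b$.

Let $r>0$ be small compared with $b$. Put $y=L_r$ and $W=y\cap V$. Then $W$ is a line of depth $B$ at $y$, independent of $L$ over $y$, and it meets $L$ in the point $P^r_B$. For small $r$ we have $\delta(P^r_B/P^r)>0$, and $L$ is generic through $P^r$ at $y$. By Lemma \ref{lem:unique}, $\delta(P^r_B/y,L)=0$. The dual of Lemma \ref{lem:half}(1) now gives
\[
\delta(W/y)=0.
\]
Hence $\delta(W/W_b)\le\delta(y/W_b)\le2b$. By the pigeonhole principle there is $U\in[2b,B-r]$ with $\delta(W_{U+r}/W_b,W_U)<\beta r$.

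Put $\sigma=(V_b,V_U)$ and $\tau=(W_b,W_U)$. Since $V_U=V_b\cap\varpi^{-r}W_{U+r}$,
\begin{equation}\label{eq:lambda}
\lambda:=\delta(\sigma/\tau,V_b)<\beta r\le D(r).
\end{equation}
Since $\delta(\sigma/x)=\delta(\tau/y)=0$,
\begin{equation}\label{eq:edges}
2h(x,\sigma,y,\tau)-h(x,\sigma)-h(y,\tau)=2r+D(r).
\end{equation}

We bound the left side of \eqref{eq:edges} in the original building. Let $n=\lfloor bN\rfloor$ and $k=\lfloor rN\rfloor$. Given $\sigma$, the possible $x$ are the points at $V_b$ off the line $V_U$. They form an affine plane $\mathbb A_\sigma$ over $\Z/p^n$. Similarly $y\in\mathbb A_\tau$. For a pair $(\sigma,\tau)$ in our relative position, the relation $y\subset x$ is the graph of an affine map $\phi\colon\mathbb A_\tau\to\mathbb A_\sigma$. In a common frame,
\[
\phi(y_1,y_2)=(p^ky_1,y_2).
\]
The image of $\phi$ is the preimage of an affine line modulo $p^k$, and together with $\sigma$ it determines $\tau$. The kernel of the linear part of $\phi$ is a direction in $\mathbb P^1(\Z/p^k)$, and together with $\tau$ it determines $V_b$.

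Let $\gamma>0$. Let $f$ and $g$ be the indicator functions of thickened definable sets containing $(x,\sigma)$ and $(y,\tau)$, whose measures realize $h$ to within $\gamma$. We may assume that $g$ has at most $Z=p^{(\delta(y/\tau)+\gamma)N}$ points in each plane. Restrict to a thickened definable set of pairs $(\sigma,\tau)$ in which at most $K=p^{(\lambda+\gamma)N}$ values of $\sigma$ share a given $\tau$ and a given kernel. Let
\[
\mathcal E=\int_{(q,\sigma,\tau)}\ \sum_{y\in\mathbb A_\tau}f(\phi(y))g(y),
\]
where the integral is over this set. Norms below are taken for $\mu$.

Expand $f$ and $g$ in characters on each plane. For a character $\omega=(\omega_1,\omega_2)$ let $\ord\omega$ be the smaller of the valuations of its coordinates. Let $g_0$ be the part of $g$ with $\ord\omega>n-k$. It is the average of $g$ over the cosets of a subgroup of index at most $p^{2k}$, so $\|g_0\|^2\le p^{2k-2n}Z\|g\|^2$.

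For a fixed $\sigma$ and a fixed direction of the image, summing over the $p^k$ parallel images gives $\sum_\tau\|F\circ\phi\|^2\le p^k\|F\|^2$ for any $F$ on $\mathbb A_\sigma$. There are $O(p^k)$ directions. By Cauchy--Schwarz, $g_0$ contributes $\ll p^{3k/2}K^{1/2}\|f\|\|g_0\|$ to $\mathcal E$.

For each pair $(\sigma,\tau)$, split the remaining characters according to
\[
i=\min\{k,\ \ord\omega_1-\ord\omega\}.
\]
A character $\chi$ of $\mathbb A_\sigma$ pulls back to $\omega=(p^k\chi_1,\chi_2)$. If this $\omega$ is in class $i$, then $\ord\chi\le n-k$ and $\ord\chi_2-\ord\chi\ge k-i$. A given $\chi$ satisfies these conditions for $O(p^i)$ directions of the image. A given $\omega$ is in class $i$ for $O(p^{k-i})$ directions of the kernel. So by Cauchy--Schwarz and Parseval, class $i$ contributes
\[
\ll\big(p^i\cdot p^k\|f\|^2\big)^{1/2}\big(Kp^{k-i}\|g\|^2\big)^{1/2}=p^kK^{1/2}\|f\|\|g\|.
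\]

Altogether $\mathcal E^2\ll K\|f\|^2\|g\|^2(k^2p^{2k}+p^{5k-2n}Z)$. Letting $\gamma\to0$ and using \eqref{eq:edges}, we get
\[
2r+D(r)\le\lambda+\max\{2r,\ 5r-2b+\delta(y/\tau)\}.
\]
By \eqref{eq:lambda}, $\delta(y/W_b)\ge\delta(y/\tau)\ge2b-3r$. So $\delta(x/V_b)\ge2b-7r$ by \eqref{eq:lip}. Let $r\to0$.
\end{proof}

\subsection{Iteration}

\begin{prop}\label{prop:descent}
Let $L$ be a generic line of depth $w$ at $x$ satisfying (a) and (b) of Definition \ref{def:def}. Suppose that every line of depth $w$ at every copy of $x$ has defect at least $D_0>0$. Then for every $u>0$ there is a line $V$ of depth $u$ at $x$ with
\begin{equation}\label{eq:goal}
\delta(V/x)=0,\qquad h(V)=h(x)-2u.
\end{equation}
\end{prop}

\begin{proof}
Order the lines satisfying \eqref{eq:goal} by truncation, including $V=x$ with $u=0$. By \eqref{eq:lip}, truncations of such lines again satisfy \eqref{eq:goal}. Suppose that their depths are bounded. Every chain has a limit, by a diagonal argument, and the limit satisfies \eqref{eq:goal} by \eqref{eq:lip}. So there is a maximal $V$, of depth $u$ say.

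Put $L'=L\cap V$, a line of depth $w$ at $V$. We claim that $(V,L')$ is defective. This is clear for $u=0$, so let $u>0$.

The vertex $x$ is a generic point at $V$, and $\delta(L/V)=2u+2w$. In particular $L'$ is generic. Apply Proposition \ref{prop:rigid} to the rectangle from $V$ to $L$. Here $D(r,u)=\delta(x/L_r)$ is not constant. Hence $\delta(V/L'_r)=D(r,0)=\delta(x/L_r)$. This gives (b), and (a) is clear.

For (c), let $\tilde L$ be a generic line of depth $w$ at $V$ with $\tilde L_\eta=L'_\eta$, where $0<\eta\le u$. Extend it to a generic line $\hat L$ of depth $w+u$. Given $V$, $x$ and $L'_\eta$, the line $L_\eta$ at $x$ passes through a known point. So
\[
\delta(x/V,L'_\eta)\ge\delta(L_\eta/V)-\eta-2\eta=2u-\eta.
\]
By Lemma \ref{lem:mix}, some copy $\tilde x$ of $x$ over $V$ lies on $\hat L$ and has $\delta(\tilde x/V,\hat L)=u$. Let $y=\hat L^{\tilde x}$, a line of depth $w$ at $\tilde x$. By \eqref{eq:last}, $\delta(y/V)=2u+2w$. On the rectangle from $V$ to $y$ we have $D(0,u)=0$, and $D(w,u)\ge D_0$ by hypothesis. By Proposition \ref{prop:rigid}, the defect $D(w,0)$ of $\tilde L$ is at least $D_0$. This proves the claim.

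Proposition \ref{prop:step} now gives a line $V'$ of depth $b>0$ at $V$ with $\delta(V'/V)=0$ and $h(V')=h(x)-2(u+b)$. By \eqref{eq:lip}, $|x-V'|=u+b$. So $V'$ is a line at $x$ which extends $V$ and satisfies \eqref{eq:goal}. This contradicts maximality.
\end{proof}

\section{Proof of Theorem \ref{thm:exp} and Corollary \ref{cor:main}}\label{sec:exp}

\subsection{From a counterexample to a defective pair}\label{sub:start}
Suppose that Theorem \ref{thm:exp} or \eqref{eq:cover} fails, and take a sequence of counterexamples. In the first case put $N=\log_p\mathcal N$. In the second put $N=\log_p(\eps^{-1})$ and $A=B(x_0,\eps)$. In both cases $N\to\infty$. Define
\[
F(t)=\lim N^{-1}\log_p\mu(T_{\lfloor tN\rfloor}A).
\]
A lattice has as many superlattices as sublattices of index $p$. So $\mu(T_kA)$ is non-decreasing in $k$, and we may assume $k\le3N$ in the counterexamples. The function $F$ is non-decreasing and $2$-Lipschitz, and $F(t)<\min\{0,F(0)+2t\}$ for some $t$.

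Let $t_1$ be maximal with $F(t_1)=F(0)+2t_1$. Then $F(t_1)<0$. Fix $w_1>0$ with $F(t_1)+2w_1<0$, and put
\[
D_1=F(t_1)+2w_1-F(t_1+w_1)>0.
\]
Choose the base point $(q,x_*)$ in $T_{\lfloor t_1N\rfloor}A$ with $h(x_*)=F(t_1)$. This is done by avoiding countably many sets of smaller measure, as in Lemma \ref{lem:dim}(2). Let $o\supset x_*$ be a superlattice of index $p^{\lfloor t_1N\rfloor}$ with $(q,o)\in A$. Let $L$ be a line of depth $w_1$ at $x_*$, generic over $(o,x_*)$.

The Lipschitz function $s\mapsto\delta(x_*/L_s)$ rises from $0$ to at least $D_1$. So there is an $s$ at which it is less than $D_1$ and has positive derivative. Put $x=L_s$ and $w=w_1-s$. Then $(x,L)$ satisfies (a) and (b).

A line of depth $w$ at a copy of $x$ is within distance $o(N)$ of a vertex in $T_kA^{C\eps}$, for some $k\le(t_1+w_1+o(1))N$. So it has $h\le F(t_1+w_1)$, and its defect is at least $D_1-\delta(x_*/x)>0$. By Proposition \ref{prop:descent}, there are lines $V$ at $x$ satisfying \eqref{eq:goal} for every $u$.

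\begin{proof}[Proof of Theorem \ref{thm:exp}]
Every non-empty set $S^\eps$ contains an $\eps$-ball, so every vertex has $h\ge-1$. This contradicts \eqref{eq:goal} with $u=1$.
\end{proof}

\subsection{From expansion to almost-covering}\label{sub:cover}
The functions on $X$ that come from $\SL_3(\Q_p)$-fixed vectors divide $X$ into one or three classes, which $T_1$ permutes cyclically. Let $S$ lie in one class. Let $E$ be the complement of $T_lS$ in the class containing $T_lS$. By the bound of Oh, $\mu(S)\mu(E)\ll(l+1)^2p^{-l}$.

\begin{proof}[Proof of Corollary \ref{cor:main}]
Let $A$ be a single ball, and choose $k$ with $p^{2k}\asymp\mathcal N$. Theorem \ref{thm:exp} gives $\mu(T_kA)\gg\mathcal N^{-\eta}$. Take three consecutive values of $l$ with $p^l\asymp\mathcal N^{3\eta}$. The sets $T_{k+l}A$ cover $X$ up to measure $O(\mathcal N^{-\eta})$. Since $\eta$ is arbitrary, this gives (2). In (1) we have $\mathcal N\asymp\eps^{-d}$, and we apply the Borel--Cantelli lemma along $\eps=2^{-n}$.
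\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:cusp}

Now let $X=\SL_3(\Z)\backslash\H^3$ and $T=\eps^{-1}$. There is only one class. Assume \eqref{eq:cover}. By Subsection \ref{sub:cover}, for almost every $x$ and all small $\eps$ we have $x\in T_{3k}B(x_0,\eps)$ for some $k$ with $p^{3k}\le T^{5/2+\eta}$. A sublattice of index $p^{3k}$ is given by an integer matrix $p^k\gamma$ with $\gamma\in\SL_3(\Z[1/p])$. Since $\Ht(\gamma)\le k\le(\frac56+\eta)\log_pT$, this gives $\kappa(x_0)\le1$. It remains to prove \eqref{eq:cover}.

\subsection{Counting plane sections}
Let $\mathcal P$ be the space of Euclidean lattices of rank two up to isometry, that is, of positive $2\times2$ Gram matrices modulo $\GL_2(\Z)$. We give it a metric coming from a $\GL_2(\R)$-invariant one, and we write $|\cdot|$ for Lebesgue measure on the Gram matrices. A \emph{section} of a lattice of rank three is its intersection with a rational plane.

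\begin{lemma}\label{lem:sections}
Fix $c>0$, and let $\Lambda_0$ lie in a fixed compact set of unimodular lattices of rank three. Let $m$ be a power of $p$ with $\rho:=m^2T^{-5}\le T^{-c}$. If $\gamma>0$ is small enough in terms of $c$, the following holds for large $T$. For every $\calS\subset\mathcal P$ with $|\calS^\eps|\le m^2\rho T^\gamma$, fewer than $m^2T^{-\gamma}$ sublattices $\Lambda\subset\Lambda_0$ with $\Lambda_0/\Lambda\cong\Z/m$ have a section in $\calS$.
\end{lemma}

\begin{proof}
We write $\lesssim$ for inequalities up to a factor $T^{O(\gamma)}$. Suppose that the lemma fails.

\emph{Pigeonholing.} For each $\Lambda$ choose a section $Y\in\calS$, and let $Y_0$ be the section of $\Lambda_0$ by the same plane. We may assume that $[Y_0:Y]$ has a fixed value $m_1$. Put $m_2=m/m_1$.

The lattice $Y_0$ lies in the unique sublattice of $\Lambda_0$ of index $m_2$ that contains $\Lambda$. A given primitive vector lies in this sublattice for $O(m^2/m_2)$ values of $\Lambda$. So we may assume that the shortest vector of $Y_0$ has length $\gtrsim m_2^{1/3}$.

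Each pair $(Y_0,Y)$ comes from at most $m_1$ lattices $\Lambda$. So there are $\theta\in(0,1]$ and a set $\mathcal Y$ of $J$ such sections $Y_0$, with
\[
J\theta\gtrsim m_2^2,
\]
each having a proportion at least $\theta$ of its sublattices of index $m_1$ in $\calS$. There are $O(H^3)$ sections of covolume at most $H$. So we may also assume that all $Y_0\in\mathcal Y$ have covolume $\gg J^{1/3}$.

Let $\psi$ be the function on $\mathcal P$ that averages $1_{\calS^\eps}$ over the sublattices of index $m_1$. Then
\[
\Sigma:=\int\psi=|\calS^\eps|/m_1^3\lesssim m_2^2\rho/m_1.
\]
Write $\psi=\psi_0+\psi_1$, where $\psi_0$ is the average of $\psi$ over the lattices of a given covolume. By the bound $7/64$ towards the Ramanujan conjecture for $\GL(2)$ \cite{KS}, the averaging operator has norm $\ll m_1^{-1/4}$ on $L^2_0(\SL_2(\Z)\backslash\H^2)$. Hence $\|\psi_1\|_2^2\ll m_1^{-1/2}\Sigma$.

Spread a unit mass uniformly over the $\eps$-ball around a Gram matrix of each $Y_0\in\mathcal Y$, and let $g$ be the resulting density on $\mathcal P$. Then $\int g=J$ and $\langle g,\psi\rangle\ge J\theta$.

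Counting dual vectors in a shell, we see that $O(H^3/T+H^2)$ sections have covolume $H(1+O(\eps))$. So
\[
m_2^{-2}\langle g,\psi_0\rangle\ll m_2^{-2}(1+TJ^{-1/3})\Sigma\lesssim\rho+\rho Tm^{-2/3}\ll\rho^{2/3}.
\]
For small $\gamma$ this is negligible, and therefore $J\theta\ll\langle g,\psi_1\rangle\le(J\|g\|_\infty)^{1/2}\|\psi_1\|_2$. Also $J\theta\le\|g\|_\infty\Sigma$. Together these give
\begin{equation}\label{eq:final}
1\lesssim\|g\|_\infty\,\frac{\rho}{m_1}\min\{1,\ m_1^{-1/2}\theta^{-1}\}.
\end{equation}

\emph{A bound for $g$.} Let $w_1,w_2\in\R^3$ be a reduced basis of a lattice in the support of $g$, with lengths $\lambda_1\le\lambda_2$. Put $H=\lambda_1\lambda_2$ and $T_1=\min\{T,J^{1/5}\}$, so that $T_1^5\ll H^3$. We count the pairs $(v_1,v_2)\in\Lambda_0^2$ whose Gram matrix is within $1/T_1$ of that of $(w_1,w_2)$.

Fix a Schwartz function $\Phi\ge0$ that is at least $1$ on a large ball and has compactly supported Fourier transform. The count is
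\[
\ll T_1^3\sum_{v_1,v_2\in\Lambda_0}\int_{\SO_3(\R)}\prod_{i=1,2}\Phi\Big(\frac{v_i-kw_i}{\lambda_i/T_1}\Big)\,dk.
\]
Apply Poisson summation. The frequencies satisfy $|\xi_i|\ll T_1/\lambda_i$.

The terms with $\xi_2=0$ recombine into a count of vectors $v_1$ in a shell. The classical error term $O(R^{3/2})$ for lattice points in a ball of radius $R$ bounds them by $O(\lambda_2^3T_1^{-2}(\lambda_1^3/T_1+\lambda_1^{3/2}))$.

For $\xi_2\ne0$ the oscillatory integral over $\SO_3(\R)$ is $O(1/(\lambda_2|\xi_2|))$. Indeed, on the unit quaternions the phase is a quadratic form with eigenvalues $\pm s_1\pm s_2$, where $s_1,s_2$ are the singular values of $\sum_i\xi_iw_i^t$. So its Hessian has rank at least two at every critical point, and stationary phase applies uniformly by compactness. These terms contribute $O(H^3T_1^{-3}\cdot T_1^5H^{-3})$.

An $\eps$-ball of Gram matrices has measure $\asymp H^3T^{-3}$. Dividing by this and using $\lambda_1\gtrsim m_2^{1/3}$, we obtain
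\[
\|g\|_\infty\lesssim(T/T_1)^3\big(1+T_1m_2^{-1/2}\big).
\]

\emph{Conclusion.} If $T_1=T$, the right side of \eqref{eq:final} is $\lesssim\rho+\rho Tm^{-1/2}\ll\rho^{3/4}$. Otherwise $T_1\gtrsim(m_2^2/\theta)^{1/5}$, so $\|g\|_\infty\lesssim T^3\theta^{2/5}m_2^{-6/5}$. Since $\theta^{2/5}\min\{1,m_1^{-1/2}\theta^{-1}\}\le m_1^{-1/5}$, the right side of \eqref{eq:final} is then $\lesssim\rho T^3m^{-6/5}=\rho^{2/5}$. In both cases \eqref{eq:final} is false for small $\gamma$.
\end{proof}

\subsection{Proof of \eqref{eq:cover}}
Suppose that \eqref{eq:cover} fails, and take $o$ and $x$ from Subsection \ref{sub:start}. Here $F(0)=-5$. With $t=t_1+s<5/2$ we have
\[
\delta(x/o)=2t,\qquad h(x)\le2t-5.
\]
Let $\Lambda_0$ be the unimodular lattice given by $(q,o)$, which is within $\eps$ of $x_0$. Put $m=p^{\lfloor tN\rfloor}$ and fix a small $\gamma>0$.

Apply \eqref{eq:goal} with $u=100$, and to the truncation of depth $50$. By the definitions of $h$ and $\delta$, there are sets $S_{100},S_{50}\subset X$ with
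\[
\mu(S_u^{C\eps})\ll_CT^{2t-5-2u+\gamma},
\]
and at least $m^2T^{-\gamma}$ sublattices $\Lambda\subset\Lambda_0$ with quotient $\Z/m$, with the following property. Each $\Lambda$ has a sublattice $\Lambda'\in S_{100}$ with cyclic quotient of order $\asymp T^{100}$, such that $\Lambda''=\Lambda'+p^U\Lambda$ lies in $S_{50}$. Here $U=\lfloor50N\rfloor$.

Let $1\ll\lambda_1\le\lambda_2\le\lambda_3$ be the successive minima of $\Lambda'$. By reduction theory, $O((\lambda_3/\lambda_1)^2)$ elements of $\SL_3(\Z)$ move the corresponding point of $\H^3$ by a bounded distance. So the $\eps$-ball around $\Lambda'$ has measure $\gg T^{-5}(\lambda_1/\lambda_3)^2$. Hence $\lambda_3\gg T^{100-t-\gamma}$, and $\lambda_1\lambda_2\ll T^{2t+\gamma}\le T^5$.

Let $Y$ be the section of $\Lambda$ by the plane spanned by the first two minima of $\Lambda'$. It has covolume $O(T^5)$, and $Y\cap\Lambda'$ has index $O(T^5)$ in $Y$. So $Y$ is also a section of $\Lambda''$. Let $\calS$ be the set of all these $Y$.

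The covolume $\Delta=mp^U$ of $\Lambda''$ is $\gg T^{50}$, while $Y$ has a basis of length $O(T^5)$. So every lattice of covolume $\Delta$ that has a section within $\eps$ of $Y$ is within $O(\eps)$ of $\Lambda''$. Such a lattice has no other section of covolume $O(T^5)$. By Siegel's mean value formula, the lattices of covolume $\Delta$ with a section in $\calS^\eps$ form a set of measure $\asymp|\calS^\eps|/\Delta^2$ in $X$. Therefore
\[
|\calS^\eps|\ll\Delta^2\mu(S_{50}^{C\eps})\ll m^4T^{-5+\gamma}.
\]
Since $t<5/2$ and $\gamma$ is arbitrarily small, this contradicts Lemma \ref{lem:sections}. This proves \eqref{eq:cover}, and with it Theorem \ref{thm:main}. \qed

\end{document}
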